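\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{conjmain}[main]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Yuk}{\mathrm{Yuk}}
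\newcommand{\comb}{\mathsf{comb}}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Mirror maps and the cone conjecture for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Morrison's cone conjecture, for both the nef and the movable cone, for Batyrev--Borisov threefolds whose divisor classes come from the ambient toric variety, and for all their smooth deformations. In particular, these threefolds have finitely many minimal models up to isomorphism. We deduce this from a general implication: genus-zero mirror symmetry implies the cone conjecture for any Calabi--Yau threefold whose Gromov--Witten invariants are non-zero in a spanning set of curve classes. The main step is to show that the mirror map is algebraic over the differential field generated by the Yukawa couplings, which allows us to continue it across any sequence of flops.
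\end{abstract}

\maketitle

\section{Introduction}

\subsection{The cone conjecture}

The mirror map of a Calabi--Yau threefold identifies the large radius region of its K\"ahler moduli space with a region near the boundary of an algebraic variety, the complex moduli space of the mirror. Its Taylor expansion has been studied closely. In particular, Ganatra--Hanlon--Hicks--Pomerleano--Sheridan \cite{GHHPS1} derived the integrality of its coefficients for Greene--Plesser pairs from homological mirror symmetry. This paper concerns its global behaviour. Morrison \cite{Mor93,Mor96} observed that if the K\"ahler moduli space is to be algebraic, as mirror symmetry suggests, then the ample and movable cones ought to be polyhedral modulo symmetries.

For example, let $X\subset(\mathbb P^1)^4$ be a general hypersurface of degree $(2,2,2,2)$. Its ample cone is simplicial, and its movable cone is tiled by infinitely many translates of the ample cone under the group generated by four birational involutions \cite{CO}. The holomorphic period of the mirror is
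\[
\sum_{k\in\Z_{\ge0}^4}\frac{(2k_1+\dots+2k_4)!}{(k_1!\cdots k_4!)^2}\,z^k,
\]
and on the first coordinate axis the mirror map is $z_1=q_1/(1+q_1)^2$. The first involution is a flop sending $q_1$ to $q_1^{-1}$. So the mirror map sends the large radius limits of two adjacent chambers to the same boundary point.

We now state the conjecture. A \emph{Calabi--Yau threefold} is a smooth connected complex projective threefold $X$ with trivial canonical bundle and $H^1(\cO_X)=0$. Let $N=H^2(X,\Z)/\mathrm{torsion}$, let $M$ be the dual lattice, and let $\rho$ be their rank. We write $\Amp(X)\subset\Mov(X)\subset N_\R$ for the ample cone and the interior of the movable cone. For an open convex cone $C$, let $C_+$ be the convex hull of $\overline C\cap N_\Q$. A \emph{minimal model} of $X$ is a Calabi--Yau threefold with a birational map to $X$, which we use to identify its lattice with $N$.

\begin{conjmain}[\cite{Mor93,Mor96}]\label{conj}
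Let $X$ be a Calabi--Yau threefold. The action of $\Aut(X)$ on $\Amp(X)_+$, and the action of $\Bir(X)$ on $\Mov(X)_+$, each admit a rational polyhedral fundamental domain.
\end{conjmain}

The two-dimensional analogue is a theorem of Sterk and Kawamata \cite{Ste,Kaw97}; see also \cite{Tot}. For threefolds, Kawamata proved a version relative to a positive-dimensional base \cite{Kaw97}, and Szendr\H oi proved that there are finitely many polarizations of bounded degree up to automorphism \cite{Sze}. Lutz showed that the statement for the ample cone is deformation invariant \cite{Lutz}. One or both statements are known for Schoen's threefold \cite{GM}, the Horrocks--Mumford quintic \cite{Fry}, general complete intersections of ample divisors in products of projective spaces \cite{CO,Yan}, threefolds with $\rho=2$ and infinite $\Bir(X)$ \cite{LP}, and a number of other explicit families. The proofs in these examples rely on a description of the cone or of a large group acting on it. We are not aware of an earlier proof for general toric hypersurfaces, or even for the mirror quintic.

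\begin{main}\label{thm:toric}
Let $X_0\subset Y$ be a Batyrev--Borisov threefold (Section \ref{sec:data}) such that $H^2(Y,\Q)\to H^2(X_0,\Q)$ is surjective, and let $X$ be a Calabi--Yau threefold deformation equivalent to $X_0$. Then Conjecture \ref{conj} holds for $X$ and for all of its minimal models, and $X$ has finitely many minimal models up to isomorphism.
\end{main}

\begin{rmk}
It follows that $X$ has finitely many contractions and fibrations up to automorphism, and that $\Aut(X)$ and $\Bir(X)$ are finitely presented \cite[Section 4]{Loo}.
\end{rmk}

\begin{rmk}
We do not treat higher dimensions, or toric complete intersections which have non-ambient divisor classes in every presentation. Kawamata's form of the conjecture \cite{Kaw97} also asserts that rational nef classes are effective. That is an instance of the abundance conjecture, and we do not address it.
\end{rmk}

\begin{example}
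Let $X_0$ be the hypersurface associated to a four-dimensional reflexive polytope $\Delta$. By Batyrev's formula for $h^{1,1}$ \cite{Bat}, the hypothesis of Theorem \ref{thm:toric} says that no two-dimensional face of $\Delta$ and its dual edge both have interior lattice points. Such polytopes are often called `favourable', and this is the connectedness condition of \cite{GHHPS2}. It holds for the mirror quintic, for which $\rho=101$.
\end{example}

\subsection{Batyrev--Borisov data}\label{sec:data}

Let $Y$ be a projective simplicial toric variety of dimension $c+3$. Let $P\subset\Z^{c+3}$ be the set of primitive generators of its rays, and $D_p$ the divisor corresponding to $p\in P$. Let $K\subset\Z^P$ be the lattice of relations among the elements of $P$. We identify $K_\Q$ with $H_2(Y,\Q)$, so that $D_p\cdot u=u_p$.

Fix a partition $P=P_1\sqcup\dots\sqcup P_c$ such that each $E_j=\sum_{p\in P_j}D_p$ is nef and Cartier. We assume that it is \emph{irreducible}: no element of $K_\R$ is positive on a non-empty proper union of the $P_j$ and zero on the rest. This is automatic if $c=1$, and it excludes products \cite{BB}. Let $X_0\subset Y$ be cut out by general sections of $E_1,\dots,E_c$. We call $X_0$ a \emph{Batyrev--Borisov threefold} if it is a Calabi--Yau threefold contained in the smooth locus of $Y$.

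\subsection{$A$-side construction}

Let $X$ be a Calabi--Yau threefold. We write
\[
\sH=H^{\mathrm{even}}(X,\C)=\C\cdot1\oplus N_\C\oplus M_\C\oplus\C\cdot\pt.
\]
By hard Lefschetz, this ring is generated by $N_\C$. Let $\kappa$ be the triple intersection form on $N$, and abbreviate $\kappa(D,D,D)$ to $\kappa(D)$. For $0\neq\beta\in M$, let $\GW(\beta)\in\Q$ be the genus-zero Gromov--Witten invariant, and set
\[
\Supp(X)=\{\beta:\GW(\beta)\ne0\}.
\]
For $t\in N_\C$ we write $q^\beta=e^{\langle t,\beta\rangle}$, and for $a\in N_\C$ we let $\partial_a$ be the derivation with $\partial_aq^\beta=\langle a,\beta\rangle q^\beta$. Define
\[
f=\sum_\beta\GW(\beta)\,q^\beta,\qquad df=\sum_\beta\GW(\beta)\,q^\beta\beta .
\]
The Yukawa couplings and the $J$-function are
\[
\Yuk(a,b,c)=\kappa(a,b,c)+\partial_a\partial_b\partial_cf,\qquad J(t)=e^t\,(1+df-2f\cdot\pt)\in\sH .
\]

\subsection{$B$-side construction}

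\begin{defn}\label{def:mirror}
We say that $X$ \emph{has a mirror} if $f$ converges absolutely on a non-empty convex open tube $\cT=\{t:\operatorname{Re}t\in O\}$, and there exist:
\begin{itemize}
\item a smooth connected quasi-projective variety $B$;
\item an algebraic vector bundle $\cV$ on $B$, with a flat connection $\nabla$ having regular singularities and semisimple monodromy;
\item an algebraic section $\Omega$ of $\cV$;
\item an open ball $U\subset B$, a holomorphic submersion $t:U\to\cT$ (the \emph{mirror map}), and a flat trivialization $\Phi:\sH\otimes\cO_U\to\cV|_U$,
\end{itemize}
such that $\Omega=\varpi\cdot\Phi(J(t))$ for a nowhere-vanishing holomorphic function $\varpi$ on $U$.
\end{defn}

Genus-zero mirror symmetry in its usual form \cite{CK} provides these data. There $\cV$ is the third cohomology of a mirror family and $\Omega$ is a relative volume form, and regularity and semisimplicity are theorems of Griffiths and Deligne.

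\subsection{Mirror symmetry implies the cone conjecture}

\begin{main}\label{thm:main}
Let $X$ be a Calabi--Yau threefold which has a mirror, and suppose that $\Supp(X)$ spans $M_\Q$. Then Conjecture \ref{conj} holds for $X$ and for all of its minimal models, and $X$ has finitely many minimal models up to isomorphism.
\end{main}

The hypotheses concern a single chamber of the movable cone, and they depend only on the deformation class of $X$. In the toric case, both the semisimplicity and the spanning condition will follow from the existence of a conifold point in the mirror family.

\subsection{Overview of proofs}

Morrison's heuristic is that every large radius limit of every minimal model should correspond to a boundary point of $B$, and that a compactification of $B$ has only finitely many deepest strata; compare \cite{AGM}. The difficulty is that the mirror map is given in only one region, and is transcendental.

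We first show that the coordinates of $B$, as functions of $t$, are algebraic over the differential field generated by the Yukawa couplings (Proposition \ref{prop:alg}). Differential relations of this kind were found in one-parameter examples by Lian--Yau \cite{LY}. By the flop formula of Li--Ruan, this field is the same for all minimal models. As Novikov fields are algebraically closed, every sufficiently irrational class $v\in\Mov(X)$ therefore determines a point of $B$ over a Novikov field.

Next we show that this point specializes to a zero-dimensional stratum of a normal crossings compactification of $B$. The residues of $\nabla$ there span a rational simplicial cone containing $v$ (Proposition \ref{prop:corner}). If $X$ is general in moduli, this cone consists of nef classes on a single minimal model. Here we use the fact that the walls of the ample cone can be read off from the cubic form and the Gromov--Witten invariants. This idea is due to Wilson \cite{Wil97,Wil99}, and it is the basis of the computations in \cite{GHMMR}.

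There are finitely many strata, and we deduce that the generators of these cones have bounded degree. Szendr\H oi's finiteness theorem turns this bound into birational automorphisms, and Looijenga's reduction theory gives the fundamental domains (Appendix \ref{app:bound}). Threefolds which are special in moduli are handled using reflections, as in \cite{Wil92,Lutz}. This proves Theorem \ref{thm:main}. In Appendix \ref{app:toric} we verify its hypotheses for Batyrev--Borisov threefolds, which gives Theorem \ref{thm:toric}.

\section{Computations in the movable cone}

Mirror symmetry plays no role in this section.

\subsection{Walls and flops}

We recall some standard facts. Any two minimal models of $X$ are related by a sequence of flops, and flops preserve the polarized Hodge structure $H^3(X,\Z)/\mathrm{torsion}$ \cite{Kol}. The ample cones of the minimal models are called \emph{chambers}. Distinct chambers are disjoint, and their closures form a locally finite cover of $\Mov(X)$. Near a nef class $D$ with $\kappa(D)>0$, the nef cone is rational polyhedral \cite[Theorem 5.7]{Kaw88}, \cite[Section 2]{Kaw97}. Call $v\in N_\R$ \emph{irrational} if it lies on no rational hyperplane. Then every irrational point of $\Mov(X)$ lies in a chamber.

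A \emph{wall} is a facet of the nef cone on which $\kappa$ is not identically zero. It spans a hyperplane $\gamma^\perp$, where $\gamma\in M$ is primitive and positive on $\Amp(X)$. It defines a birational contraction of one of three types \cite{Wil92}. A contraction of type I is small, and can be flopped. One of type II contracts a divisor to a point. One of type III contracts a divisor to a smooth curve, whose genus we call the genus of the wall.

\begin{thm}[Wilson \cite{Wil99}, with the multiple cover formula \cite{Voi}]\label{thm:wilson}
For a wall of type I or III there are integers $n_j$ $(j\ge1)$, almost all zero, such that
\[
k^3\,\GW(k\gamma)=\sum_{j\mid k}j^3n_j\qquad(k\ge1).
\]
In type I, the $n_j$ are non-negative and not all zero. In type III, if the wall has genus $g$ and the general fibre of the exceptional divisor has class $e\gamma$, then $n_e=2g-2$ and $n_j=0$ for $j\notin\{e,e/2\}$.
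\end{thm}

For such a wall and any $k\in\Z$, we set
\begin{equation}\label{eq:ak}
a_k=\sum_{j\mid k}j^3n_j=\sum_\zeta p_\zeta\,\zeta^k,\qquad\text{where}\quad p_\zeta=\sum_{j:\ \zeta^j=1}j^2n_j
\end{equation}
and $\zeta$ runs over the roots of unity. In type I, every $p_\zeta$ is non-negative. In type III of genus zero, we have $p_\zeta=-2e^2<0$ when $\zeta$ has order $e$.

\begin{thm}[Li--Ruan \cite{LR}]\label{thm:LR}
Let $X^+$ be the flop of $X$ across a wall $\gamma^\perp$ of type I. Then $\GW^+(\beta)=\GW(\beta)$ for $\beta\notin\Z\gamma$, and
\[
k^3\,\GW^+(-k\gamma)=a_{-k}\quad(k\ge1),\qquad \kappa^+(D)=\kappa(D)-a_0\langle D,\gamma\rangle^3 .
\]
\end{thm}

Call $D\in N_\R$ a \emph{Lefschetz class} if $\kappa(D)\ne0$ and multiplication by $D$ is a bijection $H^2\to H^4$. Ample classes are Lefschetz. So are rational classes in the relative interior of a wall of type I, by the hard Lefschetz theorem for semismall maps \cite[Theorem 2.3.1]{dCM}. A class on a wall of type II is not Lefschetz, because it annihilates the exceptional divisor.

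\subsection{General threefolds}

We call $X$ \emph{general} if $H^3(X,\Q)\cap(H^{2,1}\oplus H^{1,2})=0$. If $X$ is general, then so are all its minimal models.

\begin{lem}\label{lem:general}
A very general small deformation of any Calabi--Yau threefold is general. If $X$ is general, then its walls of type III have genus zero.
\end{lem}

\begin{proof}
The Kuranishi space is smooth, and the volume form together with its first derivatives spans $F^2H^3$. A rational class orthogonal to the volume form over the whole Kuranishi space is therefore orthogonal to $F^2$ and $\overline{F^2}$, and so is zero. There are countably many rational classes, which gives the first claim.

Suppose that a divisor $E$ is contracted to a curve $C$, with general fibre $\ell$. Pulling back to a resolution of $E$ and pushing forward gives a map $H^1(C,\Q)\to H^3(X,\Q)$ with image in $H^{2,1}\oplus H^{1,2}$. It multiplies the intersection form by $E\cdot\ell\neq0$, so it is injective. Hence $H^1(C,\Q)=0$ if $X$ is general.
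\end{proof}

Consider the set of Lefschetz classes which are positive on $\Supp(X)$. Let $\sK(X)$ be its connected component containing $\Amp(X)$.

\begin{lem}\label{lem:K}
If $X$ is general, then $\sK(X)=\Amp(X)$.
\end{lem}

\begin{proof}
Otherwise $\sK(X)$ contains a boundary point $D$ of $\Amp(X)$. As $D$ is nef and $\kappa(D)>0$, it lies on a wall $\gamma^\perp$, which is not of type II. By Theorem \ref{thm:wilson} and Lemma \ref{lem:general}, some multiple of $\gamma$ lies in $\Supp(X)$. This contradicts the positivity of $D$ on $\Supp(X)$.
\end{proof}

\subsection{Similarities}

The mirror will only determine the invariants of a threefold up to certain rescalings, so we make the following definition.

\begin{defn}
Let $X_1,X_2$ be Calabi--Yau threefolds. A \emph{similarity} $\phi:X_1\to X_2$ is a lattice isomorphism $N_1\to N_2$ such that $\phi(\Amp(X_1))$ meets $\Amp(X_2)$, and
\[
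\kappa_2(\phi D)=\lambda\,\kappa_1(D),\qquad \GW_2(\phi\beta)=\lambda\,\chi(\beta)\,\GW_1(\beta)
\]
for some constant $\lambda$ and some character $\chi:M_1\to\C^*$. Here $\phi$ also denotes the induced isomorphism $M_1\to M_2$.
\end{defn}

Necessarily $\lambda>0$ and $\phi(\sK(X_1))=\sK(X_2)$. Parallel transport to a small deformation is a similarity with $\lambda=1$ and $\chi=1$.

\begin{lem}\label{lem:propagate}
Let $\phi:X_1\to X_2$ be a similarity, with $X_2$ general. For every minimal model $X_1'$ of $X_1$, there is a minimal model $X_2'$ of $X_2$ such that $\phi$ is a similarity $X_1'\to X_2'$, with the same $\lambda$ and $\chi$.
\end{lem}

\begin{proof}
By induction, we may assume that $X_1'$ is the flop of $X_1$ across a wall $F\subset\gamma^\perp$. By Lemma \ref{lem:K}, $\phi(F)$ is nef on $X_2$. Some positive multiple of $\phi\gamma$ lies in $\Supp(X_2)$, and so is effective. Hence $\phi(F)$ lies in a wall $F_2$ of $X_2$. This wall contains Lefschetz classes, so it is of type I or III.

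The sequences \eqref{eq:ak} for the two walls satisfy
\begin{equation}\label{eq:a12}
a^{(2)}_k=\lambda\,\chi(\gamma)^k\,a^{(1)}_k
\end{equation}
for $k\ge1$. Distinct geometric progressions are linearly independent. So the non-zero $p^{(2)}_\zeta$ are $\lambda$ times the non-zero $p^{(1)}_\zeta$, and \eqref{eq:a12} holds for all $k\in\Z$. In particular no $p^{(2)}_\zeta$ is negative. As $X_2$ is general, this means that $F_2$ is of type I.

Let $X_2'$ be the flop across $F_2$. Theorem \ref{thm:LR}, together with \eqref{eq:a12} for $k\le0$, gives the two identities required of a similarity $X_1'\to X_2'$. The ample cones meet, because both contain a one-sided neighbourhood of an interior point of $\phi(F)$.
\end{proof}

For $D$ in the chamber of a minimal model $X'$, write $\vol(D)=\kappa'(D)$.

\begin{cor}\label{cor:G}
Let $X$ be general. The set $G$ of elements of $\mathrm{GL}(N)$ which are similarities between two minimal models of $X$ is a group. It permutes the chambers and preserves $\vol$.
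\end{cor}

\begin{proof}
Apply Lemmas \ref{lem:K} and \ref{lem:propagate} to $\phi\in G$ and to $\phi^{-1}$. They show that $\phi$ permutes the chambers, and is a similarity on each of them with the same $\lambda$. So $G$ is a group and $\vol\circ\,\phi=\lambda\vol$. The values of $\vol$ at integral points of the chambers form a set of positive integers which is mapped onto itself by multiplication by $\lambda$. Hence $\lambda=1$.
\end{proof}

\subsection{Reflections}

By a \emph{reflection} we mean an involution in $\mathrm{GL}(N)$ whose fixed locus is a hyperplane. The following lemma is essentially due to Wilson \cite{Wil92}; see also \cite{Lutz}.

\begin{lem}\label{lem:reflection}
Let $X$ be any Calabi--Yau threefold, and let $v\in\sK(X)$ be a boundary point of $\Amp(X)$. Then $v$ is fixed by a reflection preserving $\kappa$ and $\GW$.
\end{lem}

\begin{proof}
The class $v$ lies on a wall $\gamma^\perp$. This is not of type II, as $v$ is Lefschetz, nor of type I, as $v$ is positive on $\Supp(X)$. Let $\pi:X\to\bar X$ be its contraction, which is of type III.

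By Lemma \ref{lem:K}, $\sK(X)$ is the ample cone of every general small deformation of $X$. In particular it is open, so it contains an integral class $D$ in the relative interior of the wall. We have $H^2(\cO_X)=0$ and $H^i(X,mD)=0$ for $i,m>0$. So $\pi$ extends over the Kuranishi space, as the contraction defined by $D$. It is an isomorphism on the general members, and hence over the complement of a proper analytic subset. Restrict to a disc meeting this subset only at the origin. We obtain a small contraction $\cX\to\bar\cX$ over the disc.

No divisor of $X$ is contracted to a point, so $\bar X$ has compound Du Val singularities \cite[Theorem 5.35]{KM}. Thus $\bar\cX$ is locally a double cover of a manifold, with a covering involution $\iota$ preserving the map to the disc. We construct the flop following \cite[Theorem 2.4]{Kol}. Let $A$ be a divisor on $\cX$ which is ample over the disc, with image $\bar A$. Locally $\bar A+\iota^*\bar A$ is Cartier. Therefore
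\[
\cX^+=\Proj\bigoplus_{m\ge0}\cO_{\bar\cX}(-m\bar A)
\]
is locally the pullback of $\cX$ by $\iota$. In particular $\cX^+$ is smooth and projective over the disc, and its central fibre is a projective crepant resolution of $\bar X$. Any two such resolutions are related by flops over $\bar X$. As $\pi$ is extremal and divisorial, there are no such flops, so the central fibre is $X$.

The families $\cX$ and $\cX^+$ agree over the punctured disc. Parallel transport out through $\cX$ and back through $\cX^+$ gives $s\in\mathrm{GL}(N)$, which preserves $\kappa$ and $\GW$ by deformation invariance. It fixes the classes pulled back from $\bar X$, which span $\gamma^\perp$. It sends $A$ to a class which is negative on $\gamma$. So $s$ is a reflection fixing $v$.
\end{proof}

\section{Extending the mirror map}\label{sec:extend}

In this section $X$ is general, has a mirror, and $\Supp(X)$ spans $M_\Q$.

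\subsection{Normalizations}

We replace $B$ by a general $\rho$-dimensional linear section meeting $U$ transversely to the fibres of $t$. By the Lefschetz theorem this does not change the monodromy group. After shrinking $U$, we use $t$ to identify it with an open subset of $\cT$.

Shrinking $B$, we may assume that it has \'etale coordinates $x_1,\dots,x_\rho$, that $\Omega$ vanishes nowhere, and that $\cV$ is trivial. Write $\nabla=d+A$ with $A=\sum A_i\,dx_i$. Tensoring with a regular connection of rank one, we may assume that $\tr A=0$. For a derivation $\xi$, we write $A(\xi)=\sum\xi(x_i)A_i$.

Quantum multiplication by $a\in N_\C$ is the endomorphism $Q_a$ of $\sH$ given by
\[
1\mapsto a,\qquad b\mapsto\Yuk(a,b,-),\qquad\beta\mapsto\langle a,\beta\rangle\,\pt,\qquad\pt\mapsto0,
\]
for $b\in N_\C$ and $\beta\in M_\C$. Let $S$ be the endomorphism which is the identity on $H^4\oplus H^6$ and satisfies
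\[
S(1)=1+df-2f\cdot\pt,\qquad S(b)=b+\partial_b\,df-\partial_bf\cdot\pt.
\]
Direct computation gives
\begin{equation}\label{eq:S}
\partial_aS+aS=SQ_a .
\end{equation}
Hence the matrix $g=\Phi e^tS$ has constant non-zero determinant, and satisfies
\begin{equation}\label{eq:g}
\partial_ag+A(\partial_a)\,g=gQ_a,\qquad g(1)=\varpi^{-1}\Omega .
\end{equation}

\subsection{Algebraicity of the mirror map}

\begin{lem}\label{lem:rigid}
Let $\eta\in\End(\sH)$ have trace zero. Suppose that, on some open subset of $\cT$, the vector $\eta J$ lies in the span of $J$ and its first derivatives. Then $\eta=0$.
\end{lem}

\begin{proof}
The condition persists on all of $\cT$ by analytic continuation. For $a\in N$ we have $J(t+2\pi ia)=e^{2\pi ia}J(t)$. So the space of such $\eta$ is stable under conjugation by $e^{2\pi ia}$, and hence under the commuting nilpotent operators $[a,-]$. If it is non-zero, it contains a non-zero $\eta$ commuting with $N$. This $\eta$ is multiplication by a class $a+\beta+c\cdot\pt$, whose degree-zero part vanishes because $\tr\eta=0$. Then
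\[
e^{-t}\eta J=a+\beta+(c+\partial_af)\,\pt .
\]
This lies in the span of $S(1)$ and $S(N_\C)$, so it equals $S(a)$. Therefore $\beta=\partial_a\,df$ and $2\partial_af=-c$. The Fourier series $\partial_af$ has no constant term, so it vanishes. As $\Supp(X)$ spans, we get $a=0$, and then $\eta=0$.
\end{proof}

Let $\cD$ be the field of meromorphic functions on $U$ generated over $\C$ by the Yukawa couplings and all their derivatives. Let $\cE$ be the field generated over $\cD$ by $\C(B)$ and the entries of $g$.

\begin{prop}\label{prop:alg}
The field $\cE$ is a finite extension of $\cD$.
\end{prop}

\begin{proof}
Write $\nabla_i$ for the covariant derivative along $\partial/\partial x_i$. By \eqref{eq:g} we have $\varpi\in\cE$, and
\[
g(a)=\partial_a(\varpi^{-1})\,\Omega+\varpi^{-1}\sum_i\partial_a(x_i)\,\nabla_i\Omega .
\]
So $\Omega,\nabla_1\Omega,\dots,\nabla_\rho\Omega$ are linearly independent, with the same span as $g(1)$ and $g(N_\C)$. It follows that $\partial_a(x_i)\in\cE$. Together with \eqref{eq:g}, this shows that $\cE$ is stable under the $\partial_a$.

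The extension $\cE/\cD$ is finitely generated. Suppose it is not algebraic. Then $\mathrm{Der}_\cD(\cE)$ is a non-zero finite-dimensional $\cE$-vector space, on which the operators $[\partial_a,-]$ define a flat connection. This has a non-zero horizontal section on some ball $U'\subset U$. In other words, there is a non-zero derivation $\xi$ from $\cE$ to the meromorphic functions on $U'$, which kills $\cD$ and commutes with every $\partial_a$.

Set $g'=\xi g+A(\xi)g$. Apply $\xi$ to the first equation in \eqref{eq:g}. Using $\xi Q_a=0$ and the flatness of $\nabla$, we find that $g'$ satisfies the same equation as $g$. Hence $g'=\Phi\,\eta\,e^tS$ for a constant $\eta\in\End(\sH)$, and
\[
\tr\eta=\xi(\det g)/\det g+\tr A(\xi)=0 .
\]
Moreover,
\[
\Phi(\eta J)=g'(1)=\xi(\varpi^{-1})\,\Omega+\varpi^{-1}\sum_i\xi(x_i)\,\nabla_i\Omega
\]
lies in the span of $g(1)$ and $g(N_\C)$. Lemma \ref{lem:rigid} gives $\eta=0$, so $g'=0$. The last display now shows that $\xi(x_i)=0$ for all $i$, and hence $\xi g=0$. Thus $\xi=0$, a contradiction.
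\end{proof}

\subsection{Crossing walls}

For an irrational $v\in N_\R$, let $\Lambda_v$ be the Novikov field of formal sums $\sum_{m\in M_\Q}c_mq^m$ with $c_m\in\C$, having finitely many non-zero terms with $\langle v,m\rangle$ below any given bound. It is an algebraically closed complete valued field with residue field $\C$, and it carries the continuous derivations $\partial_a$. Let $\mathfrak m$ be the maximal ideal of its valuation ring. If $v$ is ample on a minimal model $X'$, then the potential $f'$ of $X'$ lies in $\mathfrak m$.

\begin{lem}\label{lem:embed}
Let $X'$ be a minimal model of $X$, and let $v\in\Amp(X')$ be irrational. There is an embedding $\cE\to\Lambda_v$ which commutes with the $\partial_a$ and sends the Yukawa couplings of $X$ to those of $X'$.
\end{lem}

\begin{proof}
By uniqueness of Fourier expansions, the Yukawa couplings of $X$ satisfy the same differential polynomial relations whether they are regarded as functions or as formal series. We claim that these relations are unchanged by a flop $X_1\dashrightarrow X_2$ across $\gamma^\perp$.

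Let $\Sigma\subset M$ be the monoid of classes which are non-negative on the ample cones of both $X_1$ and $X_2$. Let $R=\C[[\Sigma]][q^{\pm\gamma}]$. For irrational ample classes $v_i$ on $X_i$, the ring $R$ embeds in both $\Lambda_{v_1}$ and $\Lambda_{v_2}$, compatibly with the derivations. So does its fraction field. The part of the potential supported away from $\Z\gamma$ is the same for $X_1$ and $X_2$, and lies in $R$. The remaining part of the Yukawa coupling of $X_1$ is
\[
\kappa_1+\gamma^{\otimes3}\sum_jj^3n_j\,\frac{q^{j\gamma}}{1-q^{j\gamma}} .
\]
By Theorem \ref{thm:LR} and the identity $w/(1-w)=-1-w^{-1}/(1-w^{-1})$, this equals the corresponding expression for $X_2$. So the two sets of couplings are expansions of the same elements of $\operatorname{Frac}R$, which proves the claim.

We thus obtain an embedding $\cD\to\Lambda_v$. It extends to $\cE$ by Proposition \ref{prop:alg}, as $\Lambda_v$ is algebraically closed. The extension commutes with the $\partial_a$, because derivations extend uniquely along algebraic extensions.
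\end{proof}

\subsection{Corners}

Choose a smooth projective compactification $\bar B$ of $B$ with simple normal crossings boundary, and an extension $\bar\cV$ of $\cV$, with the following properties.
\begin{enumerate}
\item Near each point, with boundary $\{z_1\cdots z_k=0\}$, the bundle $\bar\cV$ has a holomorphic frame in which $\nabla=d+\sum_{i\le k}\tilde R_i\,d\log z_i$, for constant commuting matrices $\tilde R_i$.
\item The line spanned by $\Omega$ extends to a subbundle of $\bar\cV$.
\end{enumerate}
Deligne's extension satisfies (1). This property is preserved by pullback to another such compactification, so we can arrange (2) by blowing up. Let $R_i$ be the nilpotent part of $\tilde R_i$.

A \emph{corner} is a point of $\bar B$ with $k=\rho$. There are finitely many corners. At each of them we fix algebraic coordinates $z_i$, a frame as in (1), and a holomorphic generator $\omega(z)$ of the subbundle in (2).

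\begin{thm}[Mochizuki {\cite[Chapters 12 and 25]{Moc}}]\label{thm:moc}
Consider a semisimple complex local system on the complement of a normal crossings divisor in a smooth projective variety. Let $L_1,\dots,L_k$ be the logarithms of the unipotent parts of the local monodromies at a boundary point. Then the weight filtration of $\sum y_iL_i$, and in particular its Jordan type, is independent of $y\in\R_{>0}^k$.
\end{thm}

For polarized variations of Hodge structure, this is due to Cattani--Kaplan \cite{CaK}.

\begin{prop}\label{prop:corner}
Let $X'$ be a minimal model of $X$, and let $v\in\Amp(X')$ be irrational. There exist a corner $x$, a basis $D_1,\dots,D_\rho$ of $N_\Q$ with dual basis $\mu_1,\dots,\mu_\rho$, and constants $c_i\in\C^*$, such that the following hold.
\begin{enumerate}
\item[(a)] The assignment $R_i\mapsto D_i$ defines an isomorphism from the algebra $\mathcal A_x=\C[R_1,\dots,R_\rho]$ to $H^{\mathrm{even}}(X',\C)$.
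\item[(b)] Under this isomorphism, $f'\cdot\pt=F_x(c_1q^{\mu_1},\dots,c_\rho q^{\mu_\rho})$, where $F_x$ is a power series with coefficients in $\mathcal A_x$ which depends only on $x$.
\item[(c)] The interior of the cone $\sigma$ spanned by the $D_i$ contains $v$, and is contained in $\Amp(X')$.
\end{enumerate}
\end{prop}

\begin{proof}
We give $\sH$ the ring structure of $X'$, and let $Q'_a$ and $S'$ be the matrices associated to $X'$. Lemma \ref{lem:embed} gives a $\Lambda_v$-point of $B$, and an invertible matrix $g$ over $\Lambda_v$ satisfying \eqref{eq:g} with $Q'_a$ in place of $Q_a$.

\smallskip\noindent\emph{Step 1: The point specializes to a corner.}
By properness, it specializes to a closed point $x\in\bar B$. Let $z_1,\dots,z_\rho$ be local coordinates at $x$, with boundary $\{z_1\cdots z_k=0\}$. They map to non-zero elements of $\mathfrak m$, so we can write
\[
z_i=c_i\,q^{\mu_i}e^{\epsilon_i},\qquad c_i\in\C^*,\quad \mu_i\in M_\Q,\quad\langle v,\mu_i\rangle>0,\quad\epsilon_i\in\mathfrak m .
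\]
Power series in the $z_i$ converge in $\Lambda_v$, and the chain rule holds for them. So we may express $g$ in the holomorphic frame at $x$. We then set
\[
h=\exp\Big(\sum_{i\le k}\epsilon_i\tilde R_i\Big)\,g\,S'^{-1},\qquad \tilde R(a)=\sum_{i\le k}\langle a,\mu_i\rangle\,\tilde R_i .
\]
Equations \eqref{eq:S} and \eqref{eq:g} give $\partial_ah+\tilde R(a)h=ha$. Writing $h=\sum h_mq^m$, this says that
\[
\big(\langle a,m\rangle+\tilde R(a)\big)\,h_m=h_m\,a\qquad\text{for all }a\in N_\C .
\]
As $a$ is nilpotent, the image of $h_m$ lies in the joint generalized eigenspace of the $\tilde R(a)$ with eigenvalue $-m$. Hence only finitely many $h_m$ are non-zero. Their sum $h_*$ is invertible, because $h$ is, and it intertwines $a$ with the nilpotent part of $\tilde R(a)$.

The generalized eigenspaces therefore decompose $\sH$ into a direct sum of ideals. As $\sH$ is a local ring, only one $m$ occurs. Using $h_*$ to identify the fibre of $\bar\cV$ with $\sH$, we have $h=q^m$ and
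\[
\tilde R(a)=a-\langle a,m\rangle .
\]
It follows that $a\mapsto\tilde R(a)$ is injective. So $k=\rho$, and the $\mu_i$ form a basis of $M_\Q$. Let $D_i$ be the dual basis. Then $R_i=D_i$, which proves (a). Also $v=\sum\langle v,\mu_i\rangle D_i$ lies in the interior of $\sigma$.

\smallskip\noindent\emph{Step 2: The corner determines the potential.}
The vector $g(1)$ is proportional to $\Omega$, and hence to $\omega(z)$. So $\omega(z)$ is proportional to
\begin{equation}\label{eq:omega}
\exp\Big(-\sum\epsilon_iD_i\Big)\,(1+df'-2f'\cdot\pt).
\end{equation}
Reducing modulo $\mathfrak m$, we see that $\omega(0)$ is a non-zero multiple of $1\in\sH$. Thus $\omega(0)$ freely generates the fibre as an $\mathcal A_x$-module, and $\omega(z)=\alpha(z)\,\omega(0)$ for a unique $\mathcal A_x$-valued power series $\alpha$ with $\alpha(0)=1$. By (a), $\mathcal A_x$ is graded by degree in the $R_i$. Decompose
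\[
\log\alpha=\alpha^{(0)}+\sum_i\alpha_iR_i+\alpha^{(2)}+\alpha^{(3)} .
\]
Define $F_x$ to be $-\frac12\alpha^{(3)}$, expressed as a power series in the coordinates $z_ie^{\alpha_i}$. It depends only on the data fixed at $x$.

The logarithm of \eqref{eq:omega} is $-\sum\epsilon_iD_i+df'-2f'\cdot\pt$. Comparing terms of degree one gives $\alpha_i=-\epsilon_i$, that is, $z_ie^{\alpha_i}=c_iq^{\mu_i}$. Comparing terms of degree three gives (b).

\smallskip\noindent\emph{Step 3: The cone is nef.}
By (b), every element of $\Supp(X')$ is a non-negative combination of the $\mu_i$. So every interior point $D$ of $\sigma$ is positive on $\Supp(X')$. By Theorem \ref{thm:moc}, multiplication by $D$ has the same Jordan type as multiplication by the ample class $v$. Hence $D$ is a Lefschetz class. The interior of $\sigma$ is connected and contains $v$, so it lies in $\sK(X')$. This equals $\Amp(X')$ by Lemma \ref{lem:K}.
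\end{proof}

\begin{cor}\label{cor:finite}
The cones $\sigma$ of Proposition \ref{prop:corner} form finitely many orbits under the group $G$ of Corollary \ref{cor:G}.
\end{cor}

\begin{proof}
Let $M_0\subset M$ be the subgroup generated by $\Supp(X)$. It has finite index, and by Theorem \ref{thm:LR} it is the same for every minimal model. In the coordinates given by the basis $\mu_i$, it is the subgroup of $\Z^\rho$ generated by the exponents of $F_x$. In these coordinates $M$ is a lattice containing this subgroup with the fixed index $[M:M_0]$. So there are finitely many possibilities for the pair consisting of the corner $x$ and the lattice $M\subset\Q^\rho$.

Suppose that $(X',D_i',c_i')$ and $(X'',D_i'',c_i'')$ give the same pair. Then $D_i'\mapsto D_i''$ defines an element $\phi\in\mathrm{GL}(N)$. By (a), it extends to an isomorphism of even cohomology rings, which sends $\pt$ to $\lambda\cdot\pt$ for some $\lambda$. Hence $\kappa''(\phi D)=\lambda\kappa'(D)$. By (b), we have
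\[
\GW''(\phi\beta)=\lambda\,\chi(\beta)\,\GW'(\beta),
\]
where $\chi$ is any extension to $M$ of the character $\beta\mapsto\prod_i(c_i''/c_i')^{\langle D_i',\beta\rangle}$ of $M_0$. By (c), $\phi(\Amp(X'))$ meets $\Amp(X'')$. So $\phi\in G$, and $\phi(\sigma')=\sigma''$.
\end{proof}

\section{Proofs of Theorems \ref{thm:toric} and \ref{thm:main}}

\subsection{Proof of Theorem \ref{thm:main}}

We verify the criterion of Proposition \ref{prop:criterion}. Let $\hat X$ be a general small deformation of $X$, and identify its lattice with $N$. It has the same $\kappa$ and $\GW$ as $X$, so Section \ref{sec:extend} applies to it. Let $G$ be its group from Corollary \ref{cor:G}, which preserves $\Mov(\hat X)$.

By Proposition \ref{prop:corner} and Corollary \ref{cor:finite}, there are finitely many full-dimensional rational polyhedral cones with two properties: the interior of each lies in a chamber of $\hat X$, and their $G$-translates contain all irrational points of $\Mov(\hat X)$.

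Let $\sigma$ be one of these cones. We claim that only finitely many reflections $s\in G$ fix an interior point of $\sigma$. For such an $s$, the cone $\sigma\cap s\sigma$ is full-dimensional and is preserved by $s$. By Theorem \ref{thm:loo}(1), there are finitely many such intersections. Each is a rational polyhedral cone containing no line, so it has finite stabilizer in $\mathrm{GL}(N)$. This proves the claim.

Subdivide each $\sigma$ along the hyperplanes of these reflections. We obtain finitely many cones $\sigma_1,\dots,\sigma_l$ with the same two properties, such that no reflection in $G$ fixes an interior point of any $G$-translate of $\sigma_j$. Choose integral generators of each $\sigma_j$, and let $H_j$ be their sum. Set $b=\max_j\vol(H_j)$.

Now let $X'$ be a minimal model of $X$, and let $v\in\Amp(X')$ be irrational. By Lemmas \ref{lem:K} and \ref{lem:propagate}, there is a minimal model $\hat X'$ of $\hat X$ with the same $\kappa$ and $\GW$ as $X'$, such that $\sK(X')=\Amp(\hat X')$. So $v$ lies in the interior of a translate $\phi\sigma_j$ with $\phi\in G$, and this interior is contained in $\sK(X')$.

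Suppose that it contained a boundary point $w$ of $\Amp(X')$. By Lemma \ref{lem:reflection}, $w$ would be fixed by a reflection preserving $\kappa$ and $\GW$ of $X'$. As $w$ is ample on $\hat X'$, this reflection would be a similarity from $\hat X'$ to itself, and so would lie in $G$. This contradicts the construction of the $\sigma_j$.

Hence the interior of $\phi\sigma_j$ lies in $\Amp(X')$. Its chosen generators are therefore integral nef classes on $X'$, and their sum satisfies
\[
\kappa'(\phi H_j)=\vol(\phi H_j)=\vol(H_j)\le b .
\]
The theorem now follows from Proposition \ref{prop:criterion}. \qed

\subsection{Proof of Theorem \ref{thm:toric}}

By Proposition \ref{prop:toric}, $X_0$ has a mirror and $\Supp(X_0)$ spans $M_\Q$. Both properties depend only on $\kappa$ and $\GW$, so they pass to $X$. Apply Theorem \ref{thm:main}. \qed

\appendix

\section{Boundedness criterion}\label{app:bound}

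\begin{thm}[Looijenga {\cite[Theorem 3.8, Proposition 4.1, Application 4.14]{Loo}}]\label{thm:loo}
Let $\Gamma\subset\mathrm{GL}(N)$ preserve an open convex cone $C$ whose closure contains no line.
\begin{enumerate}
\item If $\Pi,\Pi'\subset C_+$ are polyhedral cones, then the set $\{\phi\Pi\cap\Pi':\phi\in\Gamma\}$ is finite.
\item If $\Gamma\cdot\Pi\supset C$ for some polyhedral cone $\Pi\subset C_+$, then the action of $\Gamma$ on $C_+$ has a rational polyhedral fundamental domain.
\end{enumerate}
\end{thm}

Every point of $C$ has a rational polyhedral neighbourhood. So (1) implies that $\Gamma\cdot\Pi$ meets $C$ in a closed subset of $C$. In (2) it therefore suffices that $\Gamma\cdot\Pi$ contain the irrational points of $C$.

The next result is due to Szendr\H oi \cite{Sze}. We include the argument for completeness.

\begin{lem}\label{lem:sze}
Fix $X$ and $b$. Up to isomorphism, there are finitely many pairs $(X',H)$ in which $X'$ is a minimal model of $X$ and $H\in N$ is ample on $X'$ with $\kappa'(H)\le b$.
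\end{lem}

\begin{proof}
By \cite{KoM}, these pairs occur among the fibres of finitely many algebraic families of polarized Calabi--Yau threefolds. They all have the same polarized integral Hodge structure on $H^3$.

In each family, consider the isometries between this fixed Hodge structure and those of the fibres. They form a union of connected components of a locus of Hodge classes of fixed norm. By \cite{CDK}, this locus has finitely many irreducible components. Along each component the period map is locally constant. By the infinitesimal Torelli theorem, the polarized threefold is then constant along it.
\end{proof}

\begin{prop}\label{prop:criterion}
Suppose that there is a constant $b$ with the following property. For every minimal model $X'$ of $X$, every irrational $v\in\Amp(X')$ lies in a cone spanned by integral nef classes $D_1,\dots,D_k$ on $X'$ with $\kappa'(\sum D_i)\le b$. Then $X$ has finitely many minimal models up to isomorphism, and Conjecture \ref{conj} holds for each of them.
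\end{prop}

\begin{proof}
The class $H=\sum D_i$ is ample, as a large multiple of it is the sum of $v$ and a nef class. By Lemma \ref{lem:sze}, the pairs $(X',H)$ which arise are isomorphic to finitely many pairs $(X_j,H_j)$. In particular there are finitely many minimal models.

Let $\Pi_j$ be the cone spanned by the integral classes $D$ such that $D$ and $H_j-D$ are both nef on $X_j$. There are finitely many such $D$. An isomorphism $(X',H)\cong(X_j,H_j)$ determines an element of $\Bir(X)$ which carries $v$ into $\Pi_j$. So the $\Bir(X)$-translates of $\sum_j\Pi_j\subset\Mov(X)_+$ contain all irrational points of $\Mov(X)$. Theorem \ref{thm:loo} gives the statement for the movable cone.

For the ample cone of a fixed $X'$, apply the same argument to the pairs $(X',H)$ only. The isomorphisms between these are automorphisms of $X'$.
\end{proof}

\section{Computation of the mirror monodromy}\label{app:toric}

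In this appendix, $X\subset Y$ is a Batyrev--Borisov threefold and $H^2(Y,\Q)\to H^2(X,\Q)$ is surjective. Consequently $H^*(Y,\C)\to\sH$ is surjective.

\begin{prop}\label{prop:toric}
The threefold $X$ has a mirror, and $\Supp(X)$ spans $M_\Q$.
\end{prop}

\subsection{The mirror theorem}

Let $\mathbb T=\operatorname{Spec}\C[K]$. For $s\in H^2(Y,\C)$, let $r\in\mathbb T$ be the point with $r^u=e^{\langle s,u\rangle}$. Write $E_j(u)=E_j\cdot u$ and $|u|=\sum_pu_p$. Consider the $\sH$-valued series
\[
I=e^s\sum_{u\in K\cap\mathrm{NE}(Y)}r^u\;\prod_{j=1}^c\prod_{k=1}^{E_j(u)}(E_j+k)\;\prod_{p\in P}\frac{\prod_{k\le0}(D_p+k)}{\prod_{k\le u_p}(D_p+k)}\ \bigg|_X .
\]
It converges in the large radius region, where $-\operatorname{Re}s$ is deep in the ample cone. Let $I_k$ be its component in $H^{2k}$. Then
\[
I_0=\sum_{u\in K,\ u\ge0}\comb(u)\,r^u,\qquad\comb(u)=\frac{\prod_jE_j(u)!}{\prod_pu_p!}.
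\]
For $c=1$, the series $I_0$ and $I_1/I_0$ are the holomorphic period and the logarithm of the mirror map in \cite{GHHPS1}.

The mirror theorem \cite{Giv}, \cite[Theorem 25]{CCIT} states that
\begin{equation}\label{eq:mirrorthm}
I=I_0\cdot J(t),\qquad t=I_1/I_0 .
\end{equation}
No twisted sectors appear, because $X$ avoids the singular locus of $Y$. The mirror map is the restriction to $X$ of $s$ plus a convergent series in $r$ with no constant term. Inverting this change of the variable $s$ shows that $f$ converges on a tube, and that $s\mapsto t$ is a submersion deep in the large radius region. The components of $I$ are linearly independent there, because $J$ and its derivatives span $\sH$.

\subsection{The local system}

The components of $I$ satisfy the GKZ system of the configuration
\[
\mathcal P=\{(p,e_j):p\in P_j,\ 1\le j\le c\}\cup\{(0,e_j):1\le j\le c\}\subset\Z^{c+3}\oplus\Z^c,
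\]
with parameter $-w_0$, where $w_0=(0,\sum e_j)$. After dividing out the torus action, this system is a cyclic $D$-module $\mathcal M$ on $\mathbb T$. It is regular holonomic \cite{Hot}. Identify $T^*\mathbb T$ with $\mathbb T\times K_\C$. Consider the open set of points $(r,y)$ at which all $y_p$ and all $E_j(y)$ are non-zero. There, the principal symbols of the GKZ operators define the reduced graph of the Horn map
\begin{equation}\label{eq:horn}
r=\mathsf h(y),\qquad\mathsf h(y)^u=\prod_j\prod_{p\in P_j}\Big(\frac{y_p}{E_j(y)}\Big)^{u_p}.
\end{equation}
Let $B\subset\mathbb T$ be the largest open set on which $\mathcal M$ is a vector bundle.

Versions of the next lemma appear in \cite{Iri,MM}.

\begin{lem}\label{lem:invariant}
The span of the components of $I$ is preserved by the monodromy of $\mathcal M|_B$.
\end{lem}

\begin{proof}
Since the $E_j$ are nef, the fan of the total space of $\bigoplus\cO(-E_j)$ is a regular triangulation of the cone spanned by $\mathcal P$. We use the better behaved GKZ system of Borisov--Horja \cite{BH1,BH2}. Its solutions are collections of functions indexed by the lattice points $w$ of this cone, and they form a local system on a Zariski open subset of $(\C^*)^{\mathcal P}$. Near the large radius limit, every solution is obtained by applying a linear functional on the orbifold cohomology of the total space to the Gamma series $(\Gamma_w)$. So the span of the components of $\Gamma_{w_0}$ is closed under analytic continuation.

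The non-zero terms of $\Gamma_{w_0}$ are indexed by classes $u\in\mathrm{NE}(Y)$, for which $E_j(u)\in\Z_{\ge0}$. Each term contains the factor $\prod_j\Gamma(-E_j-E_j(u))^{-1}$, and so is divisible by $E_1\cdots E_c$. This product vanishes on every twisted sector, since general sections of the $E_j$ have no common zero there.

On the untwisted sector, Poincar\'e duality on $X$ identifies $E_1\cdots E_c\cdot H^*(Y,\C)$ with $\sH$. Under this identification, $\Gamma_{w_0}$ is the product of $I$, a monomial, and a constant unit of $\sH$, after the usual change of signs in $r$. The lemma follows.
\end{proof}

By the Riemann--Hilbert correspondence, this subsystem of solutions corresponds to a quotient $\cV$ of $\mathcal M|_B$ with regular singularities. Let $\Omega$ be the image of the generator. On a ball in the large radius region, $\cV$ has a flat trivialization by $\sH$ in which $\Omega=I$. In view of \eqref{eq:mirrorthm}, it remains to prove semisimplicity and the spanning condition.

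Analytic continuation transforms $I$ into $TI$, where $T$ runs over the monodromy group in $\mathrm{GL}(\sH)$. Loops in the large radius region show that this group contains $e^{2\pi ia}$, for $a$ in a lattice spanning $N_\Q$.

\subsection{The conifold point}

\begin{lem}\label{lem:conifold}
The monodromy group contains an element $T=1+\delta\otimes\ell$, where $0\ne\ell\in\sH^\vee$ and $\delta\in\sH$ is a unit.
\end{lem}

\begin{proof}
Let $y\in K_\R$ have positive entries. Such vectors exist because the fan of $Y$ is complete, and they are Zariski dense in $K_\C$. For $u\in K_\R$ with non-negative entries, set
\[
\Psi(u)=\sum_j\sum_{p\in P_j}u_p\log\frac{y_p\,E_j(u)}{u_p\,E_j(y)} .
\]
By Jensen's inequality, $\Psi(u)\le0$, with equality exactly when $u$ is proportional to $y$ on each $P_j$ separately. The Hessian of $\Psi$ at $y$ is
\[
u\mapsto\sum_j\Big(\frac{E_j(u)^2}{E_j(y)}-\sum_{p\in P_j}\frac{u_p^2}{y_p}\Big),
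\]
and by Cauchy--Schwarz its kernel is described by the same condition. Any $u$ satisfying this condition is a multiple of $y$. Indeed, subtracting the largest multiple of $y$ which leaves the entries non-negative would otherwise contradict the irreducibility of the partition.

This Hessian is minus the derivative of $\log\mathsf h$. So the closure $Z$ of the image of $\mathsf h$ is a hypersurface, with conormal direction $y$ at $\mathsf h(y)$ for general $y$. By \eqref{eq:horn}, the conormal variety of $Z$ has multiplicity at most one in the characteristic cycle of $\mathcal M$. This multiplicity is the dimension of the space of vanishing cycles at a general point of $Z$ \cite{Kas}. Hence the monodromy $T$ around such a point satisfies $\rk(T-1)\le1$.

Take $y$ general, and consider the curve $r^u=\epsilon^{|u|}\,\mathsf h(y)^u$. It meets $Z$ transversely at $\epsilon=1$, because $|y|\neq0$. Along it, we have
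\[
I_0=\sum_nb_n\epsilon^n,\qquad b_n=\sum_{|u|=n}\comb(u)\,\mathsf h(y)^u .
\]
Each summand is at most $e^{\Psi(u)}$. Near the ray through $y$, it is comparable to $n^{(c-|P|)/2}e^{\Psi(u)}$ by Stirling's formula. On the slice $|u|=1$, the function $\Psi$ has a unique maximum, which is non-degenerate. As $\rk K=|P|-c-3$, Laplace's method gives
\[
b_n\asymp n^{(c-|P|)/2}\cdot n^{(\rk K-1)/2}=n^{-2}
\]
for large $n$ in the image of $|\cdot|:K\to\Z$. So the series has radius of convergence $1$ and is bounded on the unit disc. By Pringsheim's theorem it is singular at $\epsilon=1$. If it were single-valued around this regular singular point, it would be meromorphic, and then holomorphic by boundedness. So it is not single-valued.

The domain of convergence of $I_0$ is connected, and contains both the large radius region and the points with $0<|\epsilon|<1$. Travel within it to $\epsilon$ near $1$, and go around $Z$. The resulting $T$ changes $I_0$. So $T=1+\delta\otimes\ell$, where $\ell\ne0$ and the component of $\delta$ in $H^0$ is non-zero.
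\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:toric}]
Let $x\mapsto x^\vee$ act by $(-1)^k$ on $H^{2k}$, and set $(x,x')=\int_Xx^\vee x'$. This is a symplectic form on $\sH$. From the formula for $J$ we compute
\[
(J,\partial_aJ)=0,\qquad(J,aJ)=2\,\partial_af .
\]
The first identity gives $(I,dI)=0$. Continue it around the loop of Lemma \ref{lem:conifold}. We obtain
\[
\ell(I)\,d(\delta,I)-(\delta,I)\,d\ell(I)=0 .
\]
The components of $I$ are linearly independent, so $\ell$ is a non-zero multiple of $(\delta,-)$. In particular $\ell(\delta)=0$ and $\ell(\pt)\ne0$.

A non-zero monodromy-invariant subspace of $\sH$ is stable under the $e^{2\pi ia}$, so it is an ideal, and therefore contains $\pt$. It then contains $(T-1)\pt=\ell(\pt)\,\delta$, which is a unit. So the monodromy is irreducible, and $X$ has a mirror.

Finally, let $a\in N_\Q$ vanish on $\Supp(X)$. The form $Q(x,x')=(x,ax')$ is symmetric, and $Q(I,I)=0$ by the second identity. Continuing this around the same loop and dividing by $\ell(I)$ gives
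\[
2\,Q(\delta,-)+Q(\delta,\delta)\,\ell=0 .
\]
Evaluating at $\delta$ shows that $Q(\delta,\delta)=0$, and hence $Q(\delta,-)=0$. This says that $a\,\delta^\vee=0$. As $\delta$ is a unit, $a=0$. So $\Supp(X)$ spans $M_\Q$.
\end{proof}

\begin{thebibliography}{GHHPS24}

\bibitem[AGM94]{AGM} P.~Aspinwall, B.~Greene, and D.~Morrison, \emph{Calabi--Yau moduli space, mirror manifolds and spacetime topology change in string theory}, Nuclear Phys. B 416 (1994).

\bibitem[Bat94]{Bat} V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).

\bibitem[BB96]{BB} V.~Batyrev and L.~Borisov, \emph{On Calabi--Yau complete intersections in toric varieties}, in Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.

\bibitem[BH13]{BH1} L.~Borisov and R.~P.~Horja, \emph{On the better behaved version of the GKZ hypergeometric system}, Math. Ann. 357 (2013).

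\bibitem[BH15]{BH2} L.~Borisov and R.~P.~Horja, \emph{Applications of homological mirror symmetry to hypergeometric systems: duality conjectures}, Adv. Math. 271 (2015).

\bibitem[CCIT19]{CCIT} T.~Coates, A.~Corti, H.~Iritani, and H.-H.~Tseng, \emph{Some applications of the mirror theorem for toric stacks}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem[CDK95]{CDK} E.~Cattani, P.~Deligne, and A.~Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).

\bibitem[CK82]{CaK} E.~Cattani and A.~Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).

\bibitem[CK99]{CK} D.~Cox and S.~Katz, \emph{Mirror symmetry and algebraic geometry}, Amer. Math. Soc., 1999.

\bibitem[CO15]{CO} S.~Cantat and K.~Oguiso, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. 137 (2015).

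\bibitem[dCM02]{dCM} M.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 35 (2002).

\bibitem[Fry01]{Fry} M.~Fryers, \emph{The movable fan of the Horrocks--Mumford quintic}, arXiv:math/0102055.

\bibitem[GHHPS23]{GHHPS1} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano, and N.~Sheridan, \emph{Integrality of mirror maps and arithmetic homological mirror symmetry for Greene--Plesser mirrors}, arXiv preprint, 2023.

\bibitem[GHHPS24]{GHHPS2} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano, and N.~Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.

\bibitem[GHMMR23]{GHMMR} N.~Gendler, B.~Heidenreich, L.~McAllister, J.~Moritz, and T.~Rudelius, \emph{Moduli space reconstruction and weak gravity}, J. High Energy Phys. (2023).

\bibitem[Giv98]{Giv} A.~Givental, \emph{A mirror theorem for toric complete intersections}, in Topological field theory, primitive forms and related topics, Birkh\"auser, 1998.

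\bibitem[GM93]{GM} A.~Grassi and D.~Morrison, \emph{Automorphisms and the K\"ahler cone of certain Calabi--Yau manifolds}, Duke Math. J. 71 (1993).

\bibitem[Hot98]{Hot} R.~Hotta, \emph{Equivariant $D$-modules}, arXiv:math/9805021.

\bibitem[Iri11]{Iri} H.~Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier 61 (2011).

\bibitem[Kas83]{Kas} M.~Kashiwara, \emph{Systems of microdifferential equations}, Birkh\"auser, 1983.

\bibitem[Kaw88]{Kaw88} Y.~Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. 127 (1988).

\bibitem[Kaw97]{Kaw97} Y.~Kawamata, \emph{On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. 8 (1997).

\bibitem[KM83]{KoM} J.~Koll\'ar and T.~Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. 105 (1983).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

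\bibitem[Kol89]{Kol} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. 113 (1989).

\bibitem[Loo14]{Loo} E.~Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. 150 (2014).

\bibitem[LP13]{LP} V.~Lazi\'c and T.~Peternell, \emph{On the cone conjecture for Calabi--Yau manifolds with Picard number two}, Math. Res. Lett. 20 (2013).

\bibitem[LR01]{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).

\bibitem[Lut24]{Lutz} W.~Lutz, \emph{The Morrison cone conjecture under deformation}, arXiv preprint, 2024.

\bibitem[LY96]{LY} B.~Lian and S.-T.~Yau, \emph{Arithmetic properties of mirror map and quantum coupling}, Comm. Math. Phys. 176 (1996).

\bibitem[MM17]{MM} E.~Mann and T.~Mignon, \emph{Quantum $D$-modules for toric nef complete intersections}, Internat. J. Math. 28 (2017).

\bibitem[Moc07]{Moc} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I and II}, Mem. Amer. Math. Soc. 185 (2007).

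\bibitem[Mor93]{Mor93} D.~Morrison, \emph{Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque 218 (1993).

\bibitem[Mor96]{Mor96} D.~Morrison, \emph{Beyond the K\"ahler cone}, Israel Math. Conf. Proc. 9 (1996).

\bibitem[Ste85]{Ste} H.~Sterk, \emph{Finiteness results for algebraic K3 surfaces}, Math. Z. 189 (1985).

\bibitem[Sze99]{Sze} B.~Szendr\H oi, \emph{Some finiteness results for Calabi--Yau threefolds}, J. London Math. Soc. 60 (1999).

\bibitem[Tot10]{Tot} B.~Totaro, \emph{The cone conjecture for Calabi--Yau pairs in dimension 2}, Duke Math. J. 154 (2010).

\bibitem[Voi96]{Voi} C.~Voisin, \emph{A mathematical proof of a formula of Aspinwall and Morrison}, Compos. Math. 104 (1996).

\bibitem[Wil92]{Wil92} P.~M.~H.~Wilson, \emph{The K\"ahler cone on Calabi--Yau threefolds}, Invent. Math. 107 (1992); erratum, 114 (1993).

\bibitem[Wil97]{Wil97} P.~M.~H.~Wilson, \emph{Symplectic deformations of Calabi--Yau threefolds}, J. Differential Geom. 45 (1997).

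\bibitem[Wil99]{Wil99} P.~M.~H.~Wilson, \emph{Flops, Type III contractions and Gromov--Witten invariants for Calabi--Yau threefolds}, in New trends in algebraic geometry, Cambridge Univ. Press, 1999.

\bibitem[Y\'a\~n22]{Yan} J.~I.~Y\'a\~nez, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau complete intersections of products of projective spaces}, J. Pure Appl. Algebra 226 (2022).

\end{thebibliography}

\end{document}
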